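\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{NN}[thm]{}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\CA}{$C^*$-algebra}

\title{On classification of non-amenable $\cZ$-stable $C^*$-algebras}
\author{Claude}
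\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that two separable simple $\cZ$-stable \CA s are isomorphic if and only if their tensor products with $\cO_\infty$ and with the Razak--Jacelon algebra $\cW$ are isomorphic in a way which respects a natural pairing. Amenability, exactness and the UCT are not assumed, and a form of the theorem holds without simplicity. For finite simple amenable algebras in the UCT class one recovers the classification by the Elliott invariant.
\end{abstract}

\section{Introduction}

We will prove an isomorphism theorem which covers all separable $\cZ$-stable \CA s, amenable or not.

The Elliott program asks when a separable simple \CA\ is determined by its $K$-theory, its traces and the pairing between them. Kirchberg and Phillips settled the purely infinite amenable case (see \cite{Ph}). The finite unital case was settled in \cite{GLN}, \cite{EGLN2}, \cite{TWW} and \cite{CETWW} (see also \cite{CGSTW}). Gong and Lin then treated the stably projectionless case and obtained a unified statement, Theorem 14.9 of \cite{GL}: finite separable simple amenable $\cZ$-stable \CA s which satisfy the UCT are classified by the Elliott invariant. Here $\cZ$ is the Jiang--Su algebra. For non-elementary separable simple algebras, amenability together with $\cZ$-stability is equivalent to finite nuclear dimension (see \cite{CETWW} and \cite{CE}).

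Some of these hypotheses have been relaxed. Without the UCT, Schafhauser \cite{Sc2} showed that a unital embedding between unital separable simple amenable $\cZ$-stable \CA s is approximately unitarily equivalent to an isomorphism if it is invertible on $KK$-theory and on traces. A related homotopy rigidity theorem is in \cite{CDS}. Without simplicity, the amenable algebras $A\ot\cO_\infty\ot\cK$ are classified by ideal-related $KK$-theory (Kirchberg, see \cite{Ga2}), and the amenable algebras $A\ot\cW\ot\cK$ by their trace cones \cite{OAI}. All of these results use amenability. Outside the amenable class there are isomorphism theorems for special families, such as the reduced free products in \cite{ELN}. The Elliott invariant itself cannot give a general theorem, since it does not distinguish $\cW$ from $\cW\ot C^*_r(\mathbb F_2)$.

We show that the three-part form of the invariant survives in full generality. For a separable \CA\ $A$, consider
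\[
\Inv(A)=(A\ot\cO_\infty,\ A\ot\cW,\ \rho_A),\qquad
\rho_A: A\ot\cO_\infty\to M(A\ot\cW)\ot\cO_\infty,
\]
where $\rho_A(a\ot x)=(a\ot1)\ot x$. The first algebra is $KK$-equivalent to $A$ and has no traces. The second has the same traces as $A$ and is $KK$-contractible. In the setting of \cite{GL}, the two algebras amount to $K$-theory and the scaled trace cone, and $\rho_A$ induces the usual pairing.

Our main result (Theorem \ref{Tmain}) is that \emph{two separable simple $\cZ$-stable \CA s $A$ and $B$ are isomorphic if and only if $\Inv(A)\cong\Inv(B)$}. No amenability, exactness, UCT or finiteness is assumed. Simplicity can be dropped if the algebras are both unital or both stable. After adjoining units, the theorem applies to every pair of separable $\cZ$-stable \CA s. The theorem of Gong and Lin follows (Corollary \ref{CGL}), because in their setting the two tensor products are classified by \cite{Ph} and \cite{EGLN1}.

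There is also a version for maps (Theorem \ref{Trigid}). If $\phi$ is any homomorphism between separable stable \CA s, then $\phi\ot\id_\cZ$ is asymptotically unitarily equivalent to an isomorphism if and only if $\phi\ot\id_\cW$ and $\phi\ot\id_{\cO_\infty}$ are. This is a non-amenable counterpart of \cite{Sc2}. The closest earlier result which does not require amenability is Winter's localization theorem \cite{Wi}, in which two UHF-algebras take the place of $\cW$ and $\cO_\infty$.

The general plan is that of \cite{Sc1}, \cite{CGSTW} and \cite{Sc2}: we classify the lifts of a homomorphism along an extension with a small ideal. Connes' theorem and the Elliott--Kucerovsky theorem are not available here. So we replace the trace-kernel ideal by the annihilator of $B\ot\cW$ in the path algebra of $B\ot\cZ$. Its elements can be moved by operators which commute with $B$, and this gives an absorption theorem for arbitrary $B$. Following Kirchberg, we replace nuclear maps by the completely positive maps dominated by one given homomorphism. Szab\'o's uniqueness theorem \cite{Sz} applies to such classes of maps.

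Section 2 fixes notation and states the results that we quote. Section 3 proves the comparison and absorption results. Section 4 shows that tensoring with $\cO_\infty$ does not change the classification of lifts. Section 5 contains two homotopy lemmas, and Section 6 an existence theorem. In Section 7 we characterize the maps which are asymptotically unitarily equivalent to isomorphisms. The isomorphism theorem is proved in Section 8.

\section{Preliminaries}

We write $\cO$ for $\cO_\infty$. In every tensor product at most one factor is non-amenable, and factors are permuted without comment. For a \CA\ $X$, $X^\dagger$ is the forced unitization and $U(1+X)$ is the group of unitaries of $X^\dagger$ with scalar part $1$. We put $\Ad u(x)=uxu^*$. A \emph{path} in $X$ is a norm continuous function on $[0,\infty)$. Sets of homomorphisms carry the point-norm topology.

\begin{df}\label{Dequiv}
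Let $A$ be separable and let $f,g:A\to X$ be homomorphisms. Write $f\sim g$ if there is a path of contractions $v_t\in X$ such that
\[
v_tg(a)v_t^*\to f(a)\quad\text{and}\quad v_t^*f(a)v_t\to g(a)\qquad(a\in A).
\]
This is asymptotic Murray--von Neumann equivalence \cite{Ga1}. It is preserved by composition and by tensoring with identity maps, and it is implied by asymptotic unitary equivalence with unitaries in $M(X)$. Write $f\sim_s g$ if $\Ad u_t\circ g\to f$ for a path $u_t\in U(1+X)$ with $u_0=1$. In this case $f$ and $g$ are homotopic. We call $f$ an \emph{equivalence} if $f\sim g$ for some isomorphism $g$.
\end{df}

\begin{df}\label{Dinv}
Let $A$ and $B$ be separable. An isomorphism $\Inv(A)\cong\Inv(B)$ is a pair of isomorphisms $\alpha:A\ot\cO\to B\ot\cO$ and $\beta:A\ot\cW\to B\ot\cW$ such that
\[
(\bar\beta\ot\id_\cO)\circ\rho_A\ \sim\ \rho_B\circ\alpha
\]
as maps into $M(B\ot\cW)\ot\cO$. Here $\bar\beta$ is the extension of $\beta$ to multiplier algebras.
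\end{df}

\begin{NN}\label{Nssa}
Let $\mathcal D$ be $\cZ$ or $\cO$. Any two unital homomorphisms from $\mathcal D$ to $\mathcal D\cong\mathcal D\ot\mathcal D$ are related by $\sim_s$ (Theorem 2.2 of \cite{DW}). Hence $x\mapsto x\ot1_{\mathcal D}$ is an equivalence on every separable $\mathcal D$-stable algebra. Also, there is a continuous family of isomorphisms $\nu_t:\cZ\ot\cZ\to\cZ$ with $\nu_t(1\ot z)\to z$.

Fix an isomorphism $m:\cO\ot\cO\to\cO$. For $f:A\to X\ot\cO$ put $\hat f=(\id_X\ot m)\circ(f\ot\id_\cO)$. Then $\hat f(\cdot\ot1)\sim f$. If $g:A\ot\cO\to X\ot\cO$ and $f=g(\cdot\ot1)$, then $g\sim\hat f$. Thus $g$ is determined up to $\sim$ by its restriction to $A\ot1$.
\end{NN}

\begin{NN}\label{NW}
The algebra $\cW$ \cite{Ja} is separable, simple, amenable, $\cZ$-stable, stably projectionless and $KK$-contractible. It has stable rank one and a unique trace, which is bounded. We use three further facts.
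\begin{enumerate}
\item $\cW\ot R\cong\cW$ if $R$ is separable, simple and amenable and has a unique trace, which is bounded (\cite{EGLN1}, \cite{CE}).
\item Any two endomorphisms of $\cW$ which preserve strictly positive elements are related by $\sim_s$. This is Theorem 12.4 of \cite{GL} in the case of trivial $K$-theory and unique trace.
\item There is an embedding $\kappa:\cW\to\cZ$ which preserves the tracial states \cite{Ro}.
\end{enumerate}
We regard $\kappa$ as an inclusion. Fix a strictly positive contraction $h\in\cW$. Fix a continuous increasing approximate unit $(e_s)_{s\ge0}$ in $C^*(h)$ such that $e_{s'}e_s=e_s$ for $s'\ge s+1$ and $d_s:=e_{s+1}-e_s\neq0$. Then $d_sd_{s+2}=0$.
\end{NN}

\begin{thm}[Kirchberg; Theorem B of \cite{Ga2}]\label{TKir}
Let $A$ be separable and amenable, and let $X$ be $\sigma$-unital. If $f,g:A\to X\ot\cO$ send non-zero elements to full elements and have the same $KK$-class, then $f\sim g$.
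\end{thm}

\begin{NN}\label{Npath}
Put $X_\fc=C_b([0,\infty),X)/C_0([0,\infty),X)$, and identify $X$ with the constant paths. Elements of $U(1+X_\fc)$ are represented by paths in $U(1+X)$. A \emph{reparametrization} is a continuous map $r:[0,\infty)\to[0,\infty)$ with $r(t)\to\infty$. It induces an endomorphism $r^*$ of $X_\fc$ which fixes $X$. We use two standard devices.

(S) Let $x(s)$ be a bounded path in $X_\fc$. Let $p_1,p_2,\dots$ be $*$-polynomials with coefficients in $(X_\fc)^\dagger$ such that $p_n(x(s))\to0$. Lift $x(\cdot)$ to a bounded path in $C_b([0,\infty),X)$. If $s(t)\to\infty$ slowly enough, then $x=(x(s(t))_t)_t$ satisfies $p_n(x)=0$ for all $n$. In particular, homomorphisms into $X_\fc$ which are related by $\sim_s$ are conjugate under $U(1+X_\fc)$.

(F) Let $S\subset X_\fc$ be separable. If $X=X_1\ot\cK$, there is a path $T$ of isometries in $M(\cK)$ with $ST=T^*S=0$. If $X=X_1\ot\cZ$, there is a unital homomorphism $\zeta:\cZ\to\cZ_\fc$ whose range commutes with $S$. To obtain these, speed up a path of isometries $T_t$ with $T_t^*\to0$ strongly, or the family $\nu_t(\cdot\ot1)$, respectively.
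\end{NN}

The next three lemmas are known in substance; see Proposition 3.10 of \cite{Ga1}, Proposition 1.3.7 of \cite{Ph}, and Elliott's one-sided intertwining argument. We prove the forms that we need.

\begin{lem}\label{Lstable}
If $X$ is stable and $f,g:A\to X$ satisfy $f\sim g$, then $f\sim_s g$.
\end{lem}

\begin{proof}
Let $v\in X_\fc$ implement $f\sim g$. Then $v^*vg(a)=g(a)$ for all $a$. Choose $T$ as in (F) for $S=g(A)\cup\{v,v^*\}$, and put
\[
u=\exp\big(\tfrac\pi2(vT^*-Tv^*)\big)\exp\big(\tfrac\pi2(Tv^*v-v^*vT^*)\big).
\]
Left multiplication by the second factor sends $g(a)$ to $Tg(a)$, and the first factor sends this to $vg(a)$. So $\Ad u\circ g=f$. As a product of exponentials, $u$ is represented by a path starting at $1$.
\end{proof}

\begin{lem}\label{Lrep}
Let $A$ be separable and let $\sigma:A\to X_\fc$ be a homomorphism. Suppose that $r^*\sigma$ is conjugate to $\sigma$ under $U(1+X_\fc)$ for every reparametrization $r$. Then $\Ad w\circ\sigma(A)\subset X$ for some $w\in U(1+X_\fc)$.
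\end{lem}

\begin{proof}
Represent each $\sigma(a)$ by a path $\sigma_t(a)$. Let $F\subset A$ be finite and $\ep>0$. We claim that on every interval $[s,s']$ with $s$ large enough there is a continuous family $v_t\in U(1+X)$ with
\[
v_s=1\quad\text{and}\quad\|v_t\sigma_t(a)v_t^*-\sigma_s(a)\|<\ep\qquad(a\in F).
\]
Otherwise the claim fails on disjoint intervals $[s_n,s_n']$ with $s_n\to\infty$. Choose $r$ equal to $s_n$ on $[s_n,s_n']$, and write $r^*\sigma=\Ad u\circ\sigma$. Then $v_t=u_{s_n}^*u_t$ works for large $n$, a contradiction.

Apply the claim to increasing finite sets $F_n$ with dense union and to $\ep=2^{-n}$. This gives $t_n\uparrow\infty$ and families $v^n$ on $[t_n,t_{n+1}]$. Put $w_t=1$ for $t\le t_1$ and $w_t=w_{t_n}v^n_t$ on $[t_n,t_{n+1}]$. Then $w_t\sigma_t(a)w_t^*$ converges for every $a\in\bigcup_nF_n$.
\end{proof}

\begin{lem}\label{Linter}
Let $X\subset Y$ be separable \CA s. Suppose that $w_t\in U(1+Y)$ is a path with $[w_t,x]\to0$ for $x\in X$ and $\operatorname{dist}(w_tyw_t^*,X)\to0$ for $y\in Y$. Then the inclusion is an equivalence.
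\end{lem}

\begin{proof}
Fix dense sequences $(x_i)$ in $X$ and $(y_i)$ in $Y$. Start with $U_0=1$ and $F_0=\emptyset$. Given a unitary $U_n$ and a finite set $F_n\subset X$, choose $s$ such that $\|[w_t,x]\|<2^{-n}$ for $t\ge s$ and $x\in F_n$. Then choose $s'>s$ such that $U_{n+1}:=U_nw_sw_{s'}^*$ satisfies $\|U_{n+1}^*y_iU_{n+1}-x_{n,i}\|<2^{-n}$ for some $x_{n,i}\in X$ ($i\le n$). Join $U_n$ to $U_{n+1}$ by $U_nw_sw_t^*$, $t\in[s,s']$. Obtain $F_{n+1}$ by adding $x_{n+1}$ and the $x_{n,i}$ to $F_n$. Along the resulting path, $\Ad U_t|_X$ converges to an isometric homomorphism. Its range contains every $y_i$.
\end{proof}

\begin{df}\label{Ddom}
A homomorphism $f:A\to M(X)$ \emph{dominates} a completely positive map $g:A\to X$ if $g$ is a point-norm limit of finite sums $\sum_kx_k^*f(\cdot)x_k$ with $x_k\in X$. One can keep these sums bounded by replacing $x_k$ with $f(a_0)x_k$, for $a_0$ in an approximate unit. So domination is preserved by tensoring with identity maps. It is also transitive, and it is preserved by composition with homomorphisms.

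We use a special case of Proposition 4.2 of \cite{KR}.

\smallskip\noindent
(KR) If $R\subset X$ is a separable simple amenable subalgebra, then the inclusion dominates every completely positive map from $R$ into the closed ideal generated by $R$.
\end{df}

\begin{df}\label{Dadm}
Let $A$ be separable, $B$ separable and stable, and $\alpha:A\to B\ot\cO$ a homomorphism. Fix a state $\omega$ on $\cO$. For $y\in B\ot\cO$ define
\[
\alpha_y:A\to B,\qquad \alpha_y(a)=(\id\ot\omega)(y^*\alpha(a)y).
\]
A \emph{$B$-algebra} is a \CA\ $X$ with a homomorphism $B\to M(X)$. Its ideals, its quotients and $X\ot\cO$ are then $B$-algebras. A map $A\to X$ is \emph{admissible} (for $\alpha$) if it is a point-norm limit of finite sums $\sum_kx_k^*\alpha_{y_k}(\cdot)x_k$ with $x_k\in X$. A representation $\mu$ of $A$ on a Hilbert $X$-module is admissible if all the maps $\langle\xi,\mu(\cdot)\xi\rangle$ are.
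\end{df}

\begin{lem}\label{Ladm}
Let $X$ be a $B$-algebra.
\begin{enumerate}
\item A map $A\to X\ot\cO$ is admissible if and only if $\alpha$ dominates it. A map $g:A\to X$ is admissible if and only if $g\ot1_\cO$ is.
\item A completely positive map $A\to C_0((0,1],X)$ is admissible if it is so at every point.
\item Let $I\subset X$ be an ideal and $g:A\to X$ a homomorphism. If the induced map into $X/I$ and the induced representation on $I$ are admissible, then so is $g$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (KR), $\id_\cO$ dominates $\omega(\cdot)1$. Hence $\alpha$ dominates each $\alpha_y\ot1$.

Conversely, the flip on $\cO\ot\cO$ is approximately inner. So, in leg notation and on a given finite set, $\alpha(a)_{12}$ is close to $u^*\alpha(a)_{13}u$ for a finite sum $u=\sum_k1\ot c_k\ot c_k'$. Choose isometries $t_k\in M(B)$ with orthogonal ranges. Applying $\omega$ to the third leg shows that $\alpha(a)$ is close to $x^*(\alpha_y(a)\ot1)x$, where $x=\sum t_k\ot c_k$ and $y=\sum t_k^*\ot c_k'$. After cutting down $x$ and $y$ by an approximate unit, we see that $\alpha$ is admissible.

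For the second statement, observe that for any $f:A\to M(X)$ and any algebraic tensor $x\in X\ot\cO$ there are $x_k\in X$ with
\begin{equation}\label{Eslice}
(\id\ot\omega)\big(x^*(f(a)\ot1)x\big)=\sum_kx_k^*f(a)x_k .
\end{equation}

(2) Use a partition of unity.

(3) Let $g'$ be an admissible map into $X$ which is close to $g$ modulo $I$ on a given finite set. For $e$ far out in a quasicentral approximate unit of $I$, the admissible map $e^{1/2}ge^{1/2}+(1-e)^{1/2}g'(1-e)^{1/2}$ is close to $g$ on that set.
\end{proof}

\begin{NN}
Let $I$ be separable and stable. We consider representations on Hilbert $I$-modules which are isomorphic to $I$. A representation $\chi$ \emph{absorbs} $\mu$ if there is a path of unitaries $U_t$ such that, for every $x$, the operator $U_t(\chi\oplus\mu)(x)U_t^*-\chi(x)$ is compact and tends to $0$.

Suppose that $I$ is also a $B$-algebra. The admissible representations include $0$, and they are closed under countable direct sums and weak containment. So they form an eligible set in the sense of \cite{Sz}, with trivial group. Let $KK_\alpha(A,I)$ be the corresponding abelian group. It consists of the homotopy classes $[\mu,\mu']$ of pairs of admissible representations which agree modulo compact operators. The homotopies run through such pairs, and addition is direct sum. As usual, $[\mu,\mu]=0$ and $[\mu,\mu']+[\mu',\mu'']=[\mu,\mu'']$, and a class is unchanged when both entries are conjugated by the same unitary.
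\end{NN}

\begin{thm}[Theorem 2.13 of \cite{DE2} with \cite{DE1}; Section 3 of \cite{GS}]\label{TVoi}
Let $G$ be separable, $I$ separable and stable, and $\chi,\mu:G\to M(I)$ homomorphisms. Let $\mu^\infty:G\to M(I)$ be the infinite repeat of $\mu$. Suppose that for each $j\in I$ there are $V_n\in I$ with
\[
V_n^*\chi(x)V_n\to j^*\mu^\infty(x)j,\qquad V_n^*V_n\to j^*j,\qquad kV_n\to0\qquad(x\in G,\ k\in I).
\]
Then $\chi$ absorbs $\mu$.
\end{thm}

\begin{thm}[Theorem C of \cite{Sz}]\label{TSz}
Let $I$ be a separable stable $B$-algebra. Let $\mu,\mu':A\to M(I)$ be admissible representations which agree modulo $I$ and absorb all admissible representations. If $[\mu,\mu']=0$ in $KK_\alpha(A,I)$, then $\Ad u_t\circ\mu\to\mu'$ for a path $u_t\in U(1+I)$ with $u_0=1$.
\end{thm}

\section{Comparison and absorption}

\begin{df}\label{DE}
Let $B$ be separable and stable. Put $D_B=B\ot\cZ$ and $C_B=B\ot\cW\subset D_B$. Define
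\begin{align*}
J_B&=\{x\in(D_B)_\fc:\ xC_B=C_Bx=0\},\\
E_B&=\{x\in(D_B)_\fc:\ xC_B\cup x^*C_B\subset\overline{C_B(D_B)_\fc}\}.
\end{align*}
Then $E_B$ is a \CA\ and $J_B$ is an ideal of it. An element $x\in E_B$ lies in $J_B$ as soon as $xC_B=0$. Let $q:E_B\to Q_B=E_B/J_B$ be the quotient map; we also write $q$ for $q\ot\id_\cO$. The embedding $\iota_B(b)=b\ot1_\cZ$ makes $E_B$ a $B$-algebra. Reparametrizations preserve $E_B$ and $J_B$.

For a separable \CA\ $C$, let $P(C)\subset C_\fc$ consist of the classes of bounded paths which converge strictly in $M(C)$. The limit map $P(C)\to M(C)$ is onto, and $M(C)$ acts on $P(C)$ by constant multipliers. We have $P(C_B)\subset E_B$, and $P(C_B)\cap J_B$ is the kernel of the limit map. Thus
\[
M(C_B)\subset Q_B .
\]
This subalgebra is fixed by all reparametrizations, and $q\iota_B(b)$ is the multiplier $b\ot1$. We omit the subscript $B$ when it is clear.
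\end{df}

\begin{lem}\label{Lcomp}
Let $R$ be $\cZ$ or $\cW\ot\cW$, with tracial state $\tau$. Let $x_t,y^0_t,y^1_t$ be paths of positive contractions in $R$ with $y^0_ty^1_t=0$, $y^i_t\ne0$ and $\tau(x_t)/\tau(y^i_t)\to0$. Then there is a path of contractions $z_t\in\overline{(y_t^0+y^1_t)R}$ with $\|z_t^*z_t-x_t\|\to0$.
\end{lem}

\begin{proof}
Put $I_n=[n-1,n+1]\cap[0,\infty)$. Choose positive $\ep_n\to0$ with $\tau(x_t)\le\ep_n^2\tau(y_t^i)$ on $I_n$. Then $d_\tau((x_t-\ep_n)_+)\le\ep_nd_\tau(y^i_t)$ on $I_n$. The algebra $C(I_n,R)$ is exact and $\cZ$-stable, $y^i$ is full in it, and its densely defined traces are integrals of $\tau$ over $I_n$. By almost unperforation \cite{Rr}, $(x-\ep_n)_+$ is Cuntz below $y^i$ in $C(I_n,R)$. (If $\ep_n\ge1$, the former element is zero.) So there is $z_n\in\overline{y^iC(I_n,R)}$, where $i\equiv n\pmod2$, with $z_n^*z_n=(x-2\ep_n)_+$. Let $(f_n)$ be a partition of unity with $f_n$ supported in $I_n$, and put $z=\sum_nf_n^{1/2}z_n$. Consecutive terms have orthogonal ranges, so $z^*z=\sum_nf_n(x-2\ep_n)_+$.
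\end{proof}

From now on, $N$ denotes $\C$ or $\cO$.

\begin{lem}\label{Lmove}
Let $j=bj_0$ with $b\in B$ and $j_0\in J\ot N$, and let $S\subset J\ot N$ be separable. Then there is $v\in J\ot N$ with $\|v\|\le\|j\|$, $Sv=0$ and $v^*b'v=j^*b'j$ for all $b'\in B$.
\end{lem}

\begin{proof}
We have $(b\ot e_s)j_0=0$ and $S(b\ot e_s)=0$ for all $s$. Let $s(t)\ge4$ tend to infinity so slowly that $g=(1-e_{s(t)})_t\in\cZ_\fc$ satisfies $gj=j$ and $Sb(1-g)=0$. Since $\kappa$ preserves the tracial states, $\tau(g_t)\to0$.

Let $s'(t)\le s(t)-4$ tend to infinity so slowly that Lemma \ref{Lcomp} applies to $x=g$, $y^0_t=d_{s'(t)}$ and $y_t^1=d_{s'(t)+2}$. We obtain a contraction $z\in\cZ_\fc$ with $z^*z=g$, $gz=0$ and $\cW z=0$. Put $v=zj$. It lies in $J\ot N$, because $\cW z=0$. Since $z$ commutes with $B$, we have $v^*b'v=j^*b'j$ and $Sv=Sbgzj_0=0$.
\end{proof}

Fix $\alpha:A\to B\ot\cO$ as in Definition \ref{Dadm}. We call a homomorphism $\theta:A\to Q$ \emph{ample} (for $\alpha$) if $\theta\ot1_\cO$ dominates $q\alpha$. By \eqref{Eslice}, $\theta$ then dominates each $q\alpha_y$. Put
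\[
G_N=\{(x,a)\in(E\ot N)\oplus A:\ q(x)=\theta(a)\ot1\}.
\]

\begin{lem}\label{Llocal}
Let $\theta$ be ample, $g:A\to J\ot N$ admissible, $F\subset G_N$ finite and $\ep>0$. Then there is $V\in J\ot N$ with $\|V^*xV-g(a)\|<\ep$ for all $(x,a)\in F$.
\end{lem}

\begin{proof}
Assume that $F=F^*$. It suffices to treat $g=j^*\alpha_y(\cdot)j$, provided that we also arrange $SV=0$ for a given separable $S\subset J\ot N$. Indeed, for a sum of such maps we can then choose $V_1,V_2,\dots$ in turn with $V_k^*xV_l=0$ for $k\ne l$ and $(x,a)\in F$, and add them. We may also assume that $\|j\|\le1$ and that $j$ is as in Lemma \ref{Lmove}.

Since $\theta$ is ample, there are $n_1,\dots,n_p\in E$ and $k_x\in J\ot N$ such that
\[
\Big\|\sum_{i=1}^pn_i^*xn_i-\alpha_y(a)-k_x\Big\|<\ep\qquad((x,a)\in F).
\]
We will use $\cZ$ to merge these $p$ terms. Choose non-zero $c_1,\dots,c_p\in\cZ$ with $c_i^*c_{i'}=\delta_{ii'}c_1^*c_1$. Since $\cZ$ is simple and unital, $1=\sum_{l=1}^Lh_l$ with $h_l=z_l^*c_1^*c_1z_l$ for some $z_l\in\cZ$.

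By Lemma \ref{Lmove}, choose contractions $v_1,\dots,v_L\in J\ot N$ in turn such that
\[
v_l^*\alpha_y(\cdot)v_l=g,\qquad k_xv_l=0,\qquad Sn_iv_l=0,\qquad v_{l'}^*n_{i'}^*xn_iv_l=0\quad(l'<l),
\]
for all $i,i'$ and $(x,a)\in F$. By (F), choose $\zeta:\cZ\to\cZ_\fc$ commuting with $D$, with $S$ and with all elements chosen so far. Since it commutes with $C$, it multiplies $J$ into $J$. Put $V=\sum_{i,l}\zeta(c_iz_l)n_iv_l$. Then $SV=0$, and
\[
V^*xV=\sum_l\zeta(h_l)^{1/2}\,v_l^*\Big(\sum_in_i^*xn_i\Big)v_l\,\zeta(h_l)^{1/2}.
\]
This is within $\ep$ of $\sum_l\zeta(h_l)g(a)=g(a)$.
\end{proof}

\begin{thm}\label{Tabs}
Let $\theta$ be ample. Every separable subset of $E$ lies in a separable \CA\ $E_0$ with $B\subset E_0\subset E$ and $\theta(A)\subset q(E_0)$ which has the following properties. The ideal $J_0=E_0\cap J$ is stable. For both choices of $N$, the representation $(x,a)\mapsto x$ of
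\[
G_{N,0}=G_N\cap((E_0\ot N)\oplus A)
\]
on $J_0\ot N$ absorbs $(x,a)\mapsto\mu(a)$ for every admissible representation $\mu$ of $A$ on $J_0\ot N$.
\end{thm}

\begin{proof}
Let $j\in J\ot N$ and let $S\subset E\ot N$ be separable. Take $T$ as in (F), annihilating $S$ and $C$. Then $V=Tj$ lies in $J\ot N$, $V^*V=j^*j$ and $SV=0$.

We enlarge the given set countably many times. At each stage we add such elements $V$, and the elements given by Lemma \ref{Llocal}, for countable dense sets of data. We obtain $E_0$ and countable dense $*$-subrings $G'_N\subset G_{N,0}$ such that, with $I=J_0\ot N$:
\begin{enumerate}
\item[(a)] Lemma \ref{Llocal} holds with $V\in I$, for all admissible $g:A\to I$ and all finite $F\subset G'_N$;
\item[(b)] for $j\in I$ and finite $S\subset E_0\ot N$, there is $V\in I$ such that $V^*V-j^*j$ and $SV$ are arbitrarily small.
\end{enumerate}
By (b) and \cite{HR}, $J_0$ is stable.

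Let $\mu$ be admissible, $j\in I$ and $F\subset G_N'$ finite. Choose a self-adjoint $(x_0,a_0)\in G'_N$ such that $\|a_0\|\le1$ and $a_0aa_0$ is close to $a$ for $(x,a)\in F$. Apply (a) to $g=j^*\mu(\cdot)j$ and to the elements $(x_0^2,a_0^2)$ and $(x_0xx_0,a_0aa_0)$. Multiply the result on the left by $x_0$. This gives $V_1\in I$ with
\[
V_1^*xV_1\approx j^*\mu(a)j\quad((x,a)\in F),\qquad V_1^*V_1\approx j^*\mu(a_0^2)j .
\]
By (b), there is $V_2\in I$, almost annihilated by $V_1^*$ and by these $x$ and $x^*$, with $V_2^*V_2\approx j^*(1-\mu(a_0^2))j$. Then $V=V_1+V_2$ satisfies $V^*xV\approx j^*\mu(a)j$ and $V^*V\approx j^*j$. All errors can be made arbitrarily small.

Since $V$ is bounded, the same holds for every finite $F\subset G_{N,0}$. Including $(k^*k,0)$ in $F$ makes $kV$ small for a given $k\in I$. All of this applies to the admissible representation $\mu^\infty$, so Theorem \ref{TVoi} completes the proof.
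\end{proof}

\section{Classification of lifts}

\begin{df}
Let $\theta:A\to Q$ be a homomorphism. Denote by $L_N(\theta)$, or $L^\alpha_N(\theta)$, the space of admissible homomorphisms $\lambda:A\to E\ot N$ with $q\lambda=\theta\ot1$. Write $\lambda\simeq\lambda'$ if $\lambda$ and $\lambda'$ lie in the same path component.
\end{df}

Part (2) of the next theorem is the main point. Its proof uses Pimsner's Fock space pair \cite{Pi}.

\begin{thm}\label{Tlifts}
Let $\theta$ be ample.
\begin{enumerate}
\item If $\lambda\simeq\lambda'$ in $L_N(\theta)$, then $\lambda\sim_s\lambda'$.
\item The map $\sigma\mapsto\sigma\ot1$ induces a bijection $\pi_0(L_\C(\theta))\to\pi_0(L_\cO(\theta))$.
\item Let $z$ be the commutator of two elements of $U(1+E)$ whose images in $Q^\dagger$ commute with $\theta(A)$. Then $\Ad z\circ\sigma\simeq\sigma$ for all $\sigma\in L_\C(\theta)$.
\item If $A$ has the form $A_1\ot\cW$, then $\sigma\simeq\sigma'$ for all $\sigma,\sigma'\in L_\C(\theta)$.
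\end{enumerate}
\end{thm}

\begin{proof}
Each assertion involves a separable set of data. Choose $E_0$ as in Theorem \ref{Tabs} so that it contains these data and the given lifts are admissible as maps into $E_0\ot N$. Every such lift $\lambda$ absorbs all admissible representations on $J_0\ot N$; to see this, restrict Theorem \ref{Tabs} to the elements $(\lambda(a),a)$. So Theorem \ref{TSz} gives
\begin{equation}\label{Euniq}
[\lambda,\lambda']=0\text{ in }KK_\alpha(A,J_0\ot N)\quad\Longrightarrow\quad\lambda\sim_s\lambda'\text{ and }\lambda\simeq\lambda'.
\end{equation}
Here the convergence takes place in $E_0\ot N$, because $\Ad u_t\circ\lambda-\lambda'$ has values in $J_0\ot N$. A path of lifts is a homotopy of pairs, so (1) follows.

(2) Let $\cF=\C\Omega\oplus\cF_1$ be the full Fock space of $\ell^2$, with vacuum vector $\Omega$. The creation operators define a unital representation $\pi_0$ of $\cO$ on $\cF$. Their restrictions to $\cF_1$ define a unital representation $\pi_1$. The difference $\pi_0-(0\oplus\pi_1)$ has compact values.

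For $\lambda\in L_\cO(\theta)$ put $\lambda^{(i)}=(\id\ot\pi_i)\lambda$. These are admissible representations on $J_0\ot\cF$ and $J_0\ot\cF_1$. If $(x,a)\in G_{\C,0}$, then $\lambda(a)\in x\ot1+J_0\ot\cO$. Therefore
\begin{equation}\label{Efock}
\lambda^{(0)}(a)-\big(x\oplus\lambda^{(1)}(a)\big)\quad\text{is compact.}
\end{equation}
So for $\sigma\in L_\C(\theta)$ we may define
\[
\delta(\lambda,\sigma)=[\lambda^{(0)},\ \sigma\oplus\lambda^{(1)}]\in KK_\alpha(A,J_0).
\]
This class is constant when $\lambda$ moves along a path, and $\delta(\sigma'\ot1,\sigma)=[\sigma',\sigma]$. If $\sigma'\ot1\simeq\sigma\ot1$, it follows that $[\sigma',\sigma]=0$. By \eqref{Euniq}, the map in (2) is injective.

Now let $\lambda\in L_\cO(\theta)$. Theorem \ref{Tabs} gives a path of unitaries $U_t:J_0\ot\cF\to J_0$ such that $U_t(x\oplus\lambda^{(1)}(a))U_t^*-x$ lies in $J_0$ and tends to $0$ for $(x,a)\in G_{\C,0}$. By \eqref{Efock}, $U_0\lambda^{(0)}(a)U_0^*-x\in J_0$. Since $E_0\to M(J_0)\oplus Q$ is injective, there is a unique homomorphism $\sigma:A\to E_0$ which lifts $\theta$ and acts on $J_0$ as $\Ad U_0\circ\lambda^{(0)}$. It is admissible by (1) and (3) of Lemma \ref{Ladm}. Taking $x=\sigma(a)$, we see that $\Ad U_t\circ(\sigma\oplus\lambda^{(1)})\to\sigma$. Hence
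\[
\delta(\lambda,\sigma)=[\sigma,\ \Ad U_0\circ(\sigma\oplus\lambda^{(1)})]=0.
\]

It remains to show that $\lambda\simeq\sigma\ot1$. Choose a homotopy of unital homomorphisms $f_s:\cO\to\cO\ot\cO$ from $x\mapsto1\ot x$ to $x\mapsto x\ot1$. Put $\lambda_s=(\id\ot f_s)\lambda$, and apply $\pi_0$ and $\pi_1$ to the last factor. As in \eqref{Efock}, we obtain a homotopy of admissible pairs
\[
\big(\lambda_s^{(0)},\ (\sigma\ot1)\oplus\lambda_s^{(1)}\big)
\]
over $J_0\ot\cO$. At $s=0$ this is the pair defining $\delta(\lambda,\sigma)$, tensored with $1_\cO$, so its class is $0$. At $s=1$ it is $(\lambda\oplus\lambda^\infty,(\sigma\ot1)\oplus\lambda^\infty)$. Thus $[\lambda,\sigma\ot1]=0$, and \eqref{Euniq} applies.

(3) On the group generated by the two unitaries, put $c(y)=[\Ad y\circ\sigma,\sigma]$. Then
\[
c(yy')=[\Ad(yy')\circ\sigma,\Ad y\circ\sigma]+c(y)=c(y')+c(y).
\]
So $c(z)=0$, and \eqref{Euniq} applies.

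(4) Let $p=s_1s_1^*+s_2s_2^*$, where $s_1,s_2$ are two of the generating isometries of $\cO$. The algebra $\cW\ot\cO$ is simple and stable, and $\cW$ is $KK$-contractible. By Theorem \ref{TKir} and Lemma \ref{Lstable}, $\id_\cW\ot1\sim_s\id_\cW\ot p$. Tensor the resulting homotopy with $\id_{A_1}$, and compose it with $\sigma\ot\id_\cO$ and with $\sigma'\ot\id_\cO$. This is a homotopy of admissible pairs, and it gives
\[
[\sigma\ot1,\sigma'\ot1]=[\sigma\ot p,\sigma'\ot p]=2[\sigma\ot1,\sigma'\ot1].
\]
So this class is $0$. Apply \eqref{Euniq} and (2).
\end{proof}

\section{Homotopy lemmas}

For a $B$-algebra $X$, let $H_\alpha(X)$ be the space of homomorphisms $A\to X\ot\cO$ dominated by $\alpha$. By Lemma \ref{Ladm}, $L_\cO(\theta)$ is the fibre of $H_\alpha(E)\to H_\alpha(Q)$ over $\theta\ot1$.

The next proof evaluates a homotopy at a quasicentral element, as in the Connes--Higson construction \cite{CH} (see also \cite{Sh}). The existence of that element is Kirchberg's $\sigma$-ideal property \cite{Ki}.

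\begin{lem}\label{Lfib}
The map $H_\alpha(E)\to H_\alpha(Q)$ has the homotopy lifting property for cubes. Moreover, a path in $H_\alpha(Q)$ which is given by a relation $\theta\ot1\sim_sq\alpha$ has a lift which starts at $\alpha$ and ends at some $\lambda\sim_s\alpha$.
\end{lem}

\begin{proof}
Let $\lambda_y\in H_\alpha(E)$ and $\Theta_{y,s}\in H_\alpha(Q)$ be continuous families, with $y$ in a cube, $s\in[0,1]$ and $\Theta_{y,0}=q\lambda_y$. Choose a separable \CA\ $E_0$ with $B\subset E_0\subset E$ such that these are admissible maps into $E_0\ot\cO$ and $q(E_0)\ot\cO$. Put $J_0=E_0\cap J$ and
\[
Y=\{(x,f)\in E_0\oplus C([0,1],q(E_0)):\ f(0)=q(x)\}=C([0,1],E_0)/C_0((0,1],J_0).
\]
The maps $\xi_y=(\lambda_y,\Theta_{y,\cdot}):A\to Y\ot\cO$ are admissible by (2) and (3) of Lemma \ref{Ladm}.

Apply (S) to a piecewise linear approximate unit of $J_0$ which is quasicentral for $E_0$. We obtain a positive contraction $e\in D_\fc$ which commutes with $E_0$, acts as a unit on $J_0$, and annihilates $C$. So $e\in J$. The formula
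\[
\eta_s(f\ot x)=f(s(1-e))\,x\qquad(f\in C[0,1],\ x\in E_0)
\]
defines homomorphisms $C([0,1],E_0)\to E$ which vanish on $C_0((0,1],J_0)$. Thus $\eta_s:Y\to E$. These maps depend continuously on $s$ and fix $B$. They satisfy $\eta_0(x,f)=x$ and $q\eta_s(x,f)=f(s)$. Hence $(\eta_s\ot\id)\xi_y$ is the required lift.

For the last statement, the path is $\Theta_s=\Ad u_{s/(1-s)}\circ q\alpha$, with $\Theta_1=\theta\ot1$. Choose $E_0$ so that $u_t\in U(1+q(E_0)\ot\cO)$. The functions $s\mapsto u_{\min\{t,\,s/(1-s)\}}$ define a path in $U(1+Y\ot\cO)$, which shows that $\xi=(\alpha,\Theta)\sim_s\alpha$. Now apply $\eta_1\ot\id$.
\end{proof}

\begin{df}\label{DOinv}
Let $A$ and $B$ be separable and stable. A homomorphism $\phi:A\to B$ is \emph{$\cO$-invertible} if there is $\alpha':B\to A\ot\cO$ with the following property. The maps $\alpha'\phi$ and $(\phi\ot\id_\cO)\alpha'$ are homotopic to $\id_A\ot1$ and $\id_B\ot1$, through homomorphisms which both dominate and are dominated by $\id_A\ot1$ and $\id_B\ot1$, respectively.

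By Lemma \ref{Lstable}, this depends only on the class of $\phi$ under $\sim$. It holds if $\phi\ot\id_\cO\sim f$ for an isomorphism $f$, with $\alpha'=f^{-1}(\cdot\ot1)$.
\end{df}

\begin{lem}\label{Lpre}
Let $\phi:A\to B$ be $\cO$-invertible. Let $B'$ be separable and stable, let $\eta:B\to B'\ot\cO$ be a homomorphism, and let $\theta:B\to Q_{B'}$ be admissible and ample for $\eta$. Then $\sigma\mapsto\sigma\phi$ induces a bijection
\[
\pi_0(L_\C^\eta(\theta))\to\pi_0(L_\C^{\eta\phi}(\theta\phi)).
\]
\end{lem}

\begin{proof}
Let $X$ be $E_{B'}$ or $Q_{B'}$. We claim that $\lambda\mapsto\lambda\phi$ is a homotopy equivalence $H_\eta(X)\to H_{\eta\phi}(X)$, with homotopy inverse $\mu\mapsto\hat\mu\alpha'$ (see \ref{Nssa}). The map $\hat\mu\alpha'$ is dominated by $\hat\eta(\phi\ot\id)\alpha'$, hence by $\hat\eta(\cdot\ot1)\sim\eta$. So it lies in $H_\eta(X)$. The two composites are
\[
\lambda\mapsto\hat\lambda\circ(\phi\ot\id)\alpha'\quad\text{and}\quad\mu\mapsto\hat\mu\circ\alpha'\phi .
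\]
The homotopies in Definition \ref{DOinv} deform them, within the given spaces, to $f\mapsto\hat f(\cdot\ot1)$. The relation $m(\cdot\ot1)\sim_s\id_\cO$ deforms this map to the identity. This proves the claim.

By Lemma \ref{Lfib}, we have a map of Serre fibrations which is a homotopy equivalence on the total spaces and on the bases. So it is bijective on the path components of the fibres over $\theta\ot1$ and $\theta\phi\ot1$. Since $\theta\phi$ is ample for $\eta\phi$, Theorem \ref{Tlifts}(2) completes the proof.
\end{proof}

\section{Existence theorem}

\begin{lem}\label{LW}
The map $\kappa\ot\id:\cW\ot\cW\to\cZ\ot\cW$ is an equivalence. There are an equivalence $\gamma_0:\cW\to\cW\ot\cW$, which preserves strictly positive elements, and a path $u_t\in U(1+\cW\ot\cW)$ such that $\gamma=(\Ad u_t\circ\gamma_0)_t$ has the following properties.
\begin{enumerate}
\item For $w\in\cW$, $\gamma(w)$ lies in $P(\cW\ot\cW)$ and has strict limit $1\ot w$.
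\item As a map into $P(\cW\ot\cW)$, $\gamma$ is dominated by $w\mapsto1\ot w$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $R=\cZ\ot\cW$ and $R'=\overline{\cW\cZ\cW}\ot\cW$. By \ref{NW}, both are isomorphic to $\cW$, and $\kappa\ot\id:\cW\ot\cW\to R'$ is related by $\sim_s$ to an isomorphism. We show that the same holds for the inclusion $R'\subset R$.

Strictly positive elements of $R'$ and of $R$ have the same rank, so they are Cuntz equivalent. Since $R$ has stable rank one, \cite{CEI} gives a partial isometry $v\in R^{**}$ such that $vR'\subset R$ and $\Ad v:R'\to R$ is an isomorphism. Let $(c_n)$ be an approximate unit of $R'$ with $c_{n+1}c_n=c_n$, consisting of functions of one strictly positive element. By Theorem 5 of \cite{Pe}, there are unitaries $v_n\in R^\dagger$ with $v_nc_n=vc_n$. Replacing $v_n$ by $v_{n+1}\exp(i\vartheta_n(1-c_{n+1}))$ for a suitable real $\vartheta_n$, we may assume that $v_n\in U(1+R)$. Then $v_n^*v_{n+1}\in U(1+R_n)$, where $R_n$ is the two-sided annihilator of $c_n$ in $R$. The algebras $R$ and $R_n$ have stable rank one and trivial $K_1$, so these unitary groups are connected. Joining the $v_n$, we obtain a path $v_t$ starting at $1$ with $v_tc\to vc$ for $c\in R'$, as required.

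Consequently there are an isomorphism $\mu:\cW\ot\cW\to R$ and a path $u_t$ such that $\mu_t:=\mu\circ\Ad u_t^*\to\kappa\ot\id$. Put $\gamma_0(w)=\mu^{-1}(1_\cZ\ot w)$. This is an equivalence by \ref{Nssa}, and it preserves strictly positive elements. For $x\in\cW\ot\cW$,
\[
\|\gamma(w)_t\,x-(1\ot w)x\|=\|(1\ot w)\mu_t(x)-\mu_t((1\ot w)x)\|\to0 .
\]
This proves (1).

For (2), we apply (KR) in the algebra $P(\cW\ot\cW)+M(\cW\ot\cW)$. By (1), it suffices to show that every positive contraction $x\in P(\cW\ot\cW)$ with strict limit $0$ lies in the ideal generated by $1\ot\cW$. The trace is bounded, so $\tau(x_t)\to0$. Apply Lemma \ref{Lcomp} with $y^0_t=d_{s(t)}\ot e_1$ and $y^1_t=d_{s(t)+2}\ot e_1$, where $s(t)\to\infty$ slowly. The resulting path $z$ tends to $0$ strictly, and $x=z^*(1\ot e_2)z$.
\end{proof}

\begin{thm}\label{Texist}
Let $A$ and $B$ be separable and stable. Let $\alpha:A\to B\ot\cO$ be a homomorphism and $\beta:C_A\to C_B$ an isomorphism. Put $\theta(a)=\bar\beta(a\ot1)$, and suppose that $\theta\ot1\sim_s\alpha$ in $M(C_B)\ot\cO$. Then there is a homomorphism $\phi:A\to B\ot\cZ$ such that
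\begin{align}
\phi\ot1_\cO&\sim\alpha\ot1_\cZ,\label{EO}\\
\phi\ot\id_\cW&\sim(\id_B\ot\kappa\ot\id_\cW)\circ(\beta\ot\id_\cW)\circ(\id_A\ot\gamma_0).\label{EW}
\end{align}
In particular, $\phi\ot\id_\cW$ is an equivalence.
\end{thm}

\begin{proof}
Regard $\theta$ as a map into $Q_B$. It is ample. The hypothesis gives a path in $H_\alpha(Q_B)$ from $q\alpha$ to $\theta\ot1$ which is fixed by all reparametrizations. By Lemma \ref{Lfib}, it lifts to a path $\Lambda$ from $\alpha$ to some $\lambda\in L_\cO(\theta)$ with $\lambda\sim_s\alpha$. For each reparametrization $r$, $r^*\Lambda$ is another lift with the same starting point. By the homotopy lifting property, $r^*\lambda\simeq\lambda$.

By Theorem \ref{Tlifts}(2), there is $\sigma\in L_\C(\theta)$ with $\sigma\ot1\simeq\lambda$, and $r^*\sigma\simeq\sigma$ for every $r$. By Theorem \ref{Tlifts}(1), (S) and Lemma \ref{Lrep}, $\sigma$ is unitarily conjugate to a homomorphism $\phi:A\to D_B$. Since $\sigma\ot1\sim_s\lambda\sim_s\alpha$, the constant maps $\phi\ot1$ and $\alpha\ot1_\cZ$ are conjugate in $(D_B\ot\cO)_\fc$. This is \eqref{EO}.

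To prove \eqref{EW}, replace $A$, $B$ and $\alpha$ by $A\ot\cW$, $B\ot\cW$ and $\alpha\ot\id_\cW$. We have $D_{B\ot\cW}=D_B\ot\cW$ and $C_{B\ot\cW}=C_B\ot\cW$. The map
\[
\theta\ot\id_\cW:A\ot\cW\to M(C_B\ot\cW)\subset Q_{B\ot\cW}
\]
is ample. We exhibit two admissible lifts of it. The first is $\sigma\ot\id_\cW$, followed by the natural map $E_B\ot\cW\to E_{B\ot\cW}$. The second is
\[
\sigma'=(\beta\ot\id_\cW)\circ(\id_A\ot\gamma):A\ot\cW\to P(C_B\ot\cW).
\]
It lifts $\theta\ot\id_\cW$ by Lemma \ref{LW}(1). By Lemma \ref{LW}(2), it is dominated by the constant multiplier-valued map $\theta\ot\id_\cW$. Since $\alpha$ dominates $\theta\ot1$ in $M(C_B)\ot\cO$, it follows that $\alpha\ot\id_\cW$ dominates $\sigma'\ot1$. So $\sigma'$ is admissible.

By (4) and (1) of Theorem \ref{Tlifts} and by (S), the two lifts are unitarily conjugate. The first is conjugate to the left side of \eqref{EW}. The second is obtained from the right side by conjugating with a path of unitary multipliers of $C_B\ot\cW$. This proves \eqref{EW}. Finally, the right side of \eqref{EW} is a composition of equivalences.
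\end{proof}

\section{Asymptotic unitary equivalence to an isomorphism}

By Lemma \ref{Lstable}, a homomorphism between separable stable algebras is an equivalence exactly when it is asymptotically unitarily equivalent to an isomorphism. As in \cite{Sc2}, we will first invert a map modulo $J$ and then lift the inverse. That paper uses the connectedness of the unitary group of a tracial relative commutant. Step 2 below replaces this by a commutator argument.

\begin{thm}\label{Trigid}
Let $\phi:A\to B$ be a homomorphism between separable stable \CA s. The following are equivalent.
\begin{enumerate}
\item $\phi\ot\id_\cZ$ is an equivalence.
\item $\phi\ot\id_\cW$ and $\phi\ot\id_\cO$ are equivalences.
\item $\phi\ot\id_\cW$ is an equivalence and $\phi$ is $\cO$-invertible.
\end{enumerate}
\end{thm}

\begin{proof}
Since $\cW$ and $\cO$ are $\cZ$-stable, (1) implies (2). By Definition \ref{DOinv}, (2) implies (3).

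Assume (3). Then $\phi$ is injective and its range is full. The Hilbert module $\overline{\phi(A)B}$ is full, countably generated and isomorphic to its infinite multiple. So it is isomorphic to $B$ \cite{Br}. After changing $\phi$ within its class under $\sim$, we may therefore assume that $\phi$ is non-degenerate. Put $\Phi=\phi\ot\id_\cZ$. Then $\overline{\Phi(C_A)C_B}=C_B$, so $\Phi$ maps $E_A$ into $E_B$ and $J_A$ into $J_B$.

\smallskip
\emph{Step 1: an inverse modulo $J$.}
There are an isomorphism $\beta:C_A\to C_B$ and a path $v_t\in U(1+C_B)$ such that $v\beta(c)v^*=\Phi(c)$ in $(C_B)_\fc$ for $c\in C_A$. Then $vC_B=\Phi(C_A)v$ and $v^*C_B\subset\overline{C_Bv^*C_B}$. Hence $v\in U(1+E_B)$, and likewise $u:=\beta^{-1}(v)\in U(1+E_A)$. Note that $\beta^{-1}\Phi(c)=ucu^*$. Define
\[
\theta:B\to Q_A,\quad\theta(b)=q(u)^*\,\bar\beta^{-1}(b\ot1)\,q(u),\qquad y=\Phi(u)^*v\in U(1+E_B).
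\]
We claim that
\begin{equation}\label{Einv}
\theta\phi=q\iota_A,\qquad\Phi\theta=\Ad q(y)\circ q\iota_B,\qquad[y,\Phi(C_A)]=0.
\end{equation}
Let $x\in P(C_A)$ have limit $\bar\beta^{-1}(\phi(a)\ot1)$. For $c\in C_A$,
\[
u^*xu\,c=u^*x\,\beta^{-1}\Phi(c)\,u=u^*\beta^{-1}\Phi((a\ot1)c)\,u=(a\ot1)c .
\]
This gives the first identity. Next,
\[
v(b\ot1)v^*\,\Phi(c)=\Phi\beta^{-1}((b\ot1)\beta(c)).
\]
So $\Phi(\bar\beta^{-1}(b\ot1))=q(v(b\ot1)v^*)$, which gives the second identity. The third follows from $v\Phi(c)v^*=\Phi\beta^{-1}\Phi(c)=\Phi(ucu^*)$.

\smallskip
\emph{Step 2: replacing $y$ by a commutator.}
For $c\in C_B$ and fixed $s$, we have $\Ad(v_{s'}v_s^*)(c)\to\Phi\beta^{-1}(v_s^*cv_s)$ as $s'\to\infty$. Let $g(s)\ge s$ be a continuous function which grows fast enough, and put $w_s=v_{g(s)}v_s^*$. Then $\operatorname{dist}(w_scw_s^*,\Phi(C_A))\to0$ for all $c\in C_B$. By \eqref{Einv}, $[w_s^*yw_s,c]\to0$ in $(D_B)_\fc$. Also, $w_s$ asymptotically commutes with $\Phi(C_A)$. By (S), there is $w\in U(1+(D_B)_\fc)$ such that $w$ commutes with $\Phi(C_A)$ and $w^*yw$ commutes with $C_B$.

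By non-degeneracy, $w\in U(1+E_B)$, and both $q(w)$ and $q(y)$ commute with $q\iota_B\phi(A)$. Moreover, $q(w^*yw)$ commutes with $q\iota_B(B)$. So the commutator $z=w^*ywy^*$ satisfies
\begin{equation}\label{Ez}
\Ad q(z)\circ\Phi\theta=q\iota_B .
\end{equation}

\emph{Step 3: lifting the inverse.}
Let $\alpha'$ be as in Definition \ref{DOinv}. The maps $\theta\ot1$ and $(\theta\phi\ot\id)\alpha'=q\alpha'$ dominate each other. So $\theta$ is admissible and ample for $\alpha'$. Since $\iota_A\in L_\C^{\alpha'\phi}(\theta\phi)$, Lemma \ref{Lpre} gives $\psi\in L^{\alpha'}_\C(\theta)$ with $\psi\phi\simeq\iota_A$.

The map $\Phi\psi\ot1$ is dominated by $(\phi\ot\id)\alpha'$, hence by $\id_B\ot1$. By \eqref{Ez}, $\psi'=\Ad z\circ\Phi\psi$ lies in $L_\C^{\id\ot1}(q\iota_B)$. In $L_\C^{\phi\ot1}(q\iota_B\phi)$, Theorem \ref{Tlifts}(3) gives
\[
\psi'\phi=\Ad z\circ\Phi\psi\phi\simeq\Phi\psi\phi\simeq\Phi\iota_A=\iota_B\phi .
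\]
By the injectivity in Lemma \ref{Lpre}, $\psi'\simeq\iota_B$.

\smallskip
\emph{Step 4: intertwining.}
By Theorem \ref{Tlifts}(1) and (S), $\psi\phi$ is unitarily conjugate to $\iota_A$, and $\Phi\psi$ is unitarily conjugate to $\iota_B$. After conjugating $\psi$ in $(D_A)_\fc$, we have
\[
\psi\phi=\iota_A\quad\text{and}\quad\Phi\psi=\Ad U\circ\iota_B
\]
for a path $U_t\in U(1+D_B)$. So $U_t$ asymptotically commutes with $\phi(A)\ot1$, and the distance from $U_t(b\ot1)U_t^*$ to $\phi(A)\ot\cZ$ tends to $0$.

Put $U'_t=(\id_B\ot\nu_t)(U_t\ot1_\cZ)$. For $b\in B$ and $x\in\cZ$,
\[
\big\|U_t'(b\ot x)U_t'^*-(\id_B\ot\nu_t)\big(U_t(b\ot1)U_t^*\ot x\big)\big\|\to0 .
\]
Hence Lemma \ref{Linter} applies to $\phi(A)\ot\cZ\subset B\ot\cZ$ and the path $U'_t$. This proves (1).
\end{proof}

\section{Isomorphism theorem}

\begin{thm}\label{Tstable}
Let $A$ and $B$ be separable \CA s, and let $(\alpha,\beta)$ be an isomorphism $\Inv(A)\cong\Inv(B)$. Then there is an isomorphism
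\[
\Psi:A\ot\cK\ot\cZ\to B\ot\cK\ot\cZ
\]
whose restriction to $A\ot\cK\ot1$ satisfies \eqref{EO} and \eqref{EW} for the maps $\alpha(\cdot\ot1)\ot\id_\cK$ and $\beta\ot\id_\cK$.
\end{thm}

\begin{proof}
Restrict the relation in Definition \ref{Dinv} to $A\ot1$, and tensor it with $\id_\cK$. Apply Lemma \ref{Lstable} in the stable algebra
\[
M(B\ot\cW)\ot\cK\ot\cO\subset M(C_{B\ot\cK})\ot\cO .
\]
This verifies the hypothesis of Theorem \ref{Texist}, which gives $\phi:A\ot\cK\to B\ot\cK\ot\cZ$ such that $\phi\ot\id_\cW$ is an equivalence. By \eqref{EO} and \ref{Nssa}, $\phi\ot\id_\cO\sim\alpha\ot\id_\cK\ot1_\cZ$, which is an equivalence as well. By Theorem \ref{Trigid}, $(\id\ot\nu_0)\circ(\phi\ot\id_\cZ)\sim\Psi$ for an isomorphism $\Psi$. Finally, $\Psi(\cdot\ot1)\sim\phi$ by \ref{Nssa}.
\end{proof}

\begin{thm}\label{Tmain}
Let $A$ and $B$ be separable $\cZ$-stable \CA s.
\begin{enumerate}
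\item Suppose that $A$ and $B$ are both simple, or both unital, or both stable. Then $A\cong B$ if and only if $\Inv(A)\cong\Inv(B)$.
\item In general, $A\cong B$ if and only if there is an isomorphism $(\alpha,\beta):\Inv(A^\dagger)\cong\Inv(B^\dagger)$ with $\alpha(A\ot\cO_\infty)=B\ot\cO_\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
The ``only if'' parts are clear. Given an isomorphism of invariants, let $\Psi$ be as in Theorem \ref{Tstable}, and put $\phi=\Psi(\cdot\ot1)$. The stable case of (1) is immediate.

Suppose that $A$ and $B$ are unital. In this paragraph we do not assume that they are $\cZ$-stable. The projections $\phi(1_A\ot e_{11})$ and $1_B\ot e_{11}\ot1_\cZ$ are full. By \eqref{EO}, they have the same class in $K_0(B\ot\cZ\ot\cO)=K_0(B\ot\cZ)$. Full projections over a unital $\cZ$-stable \CA\ with the same $K_0$-class are equivalent \cite{Ji}. So $\Psi$, followed by conjugation with a partial isometry, gives $A\ot\cZ\cong B\ot\cZ$. By \eqref{EO}, this isomorphism carries $I\ot\cZ$ onto $I'\ot\cZ$ whenever $I$ and $I'$ are ideals with $\alpha(I\ot\cO)=I'\ot\cO$. This proves the unital case of (1). Applied to $A^\dagger$ and $B^\dagger$, it proves (2).

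It remains to consider simple $A$ and $B$. If one of them is unital, then so is the other, because $A\ot\cO\cong B\ot\cO$. So assume that both are non-unital. They are stably isomorphic. By \cite{Rr} and \cite{FLL}, they are both purely infinite or both of stable rank one. In the first case they are stable, and we are done.

In the second case, let $a\in A\ot e_{11}$ and $b\in B\ot e_{11}$ be strictly positive. By \eqref{EW}, $\phi(a)\ot h$ is Cuntz equivalent to $b\ot h\ot h$ in $B\ot\cK\ot\cZ\ot\cZ$. In $\mathrm{Cu}(\cZ)$ we have $\langle h\rangle\le\langle1\rangle$ and $n\langle1\rangle\le(n+1)\langle h\rangle$ for all $n$. Also, $\mathrm{Cu}(B\ot\cZ)\to\mathrm{Cu}(B\ot\cZ\ot\cZ)$ is an isomorphism. Hence every functional on $\mathrm{Cu}(B\ot\cZ)$ takes the same value on $\langle\phi(a)\rangle$ and $\langle b\ot1\rangle$. These classes are not compact, because $A$ and $B$ are non-unital and have stable rank one. So they are equal, by almost unperforation (see Theorem 6.6 of \cite{ERS}). By \cite{CEI}, the corresponding Hilbert modules are isomorphic. Their algebras of compact operators are $A\ot\cZ\cong A$ and $B\ot\cZ\cong B$.
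\end{proof}

The next corollary is an analogue of Winter's localization theorem in which one of the two UHF-algebras is replaced by $\cO_\infty$.

\begin{cor}
Let $A$ and $B$ be as in Theorem \ref{Tmain}(1), and let $U$ be a UHF-algebra. Suppose that $\alpha:A\ot\cO_\infty\to B\ot\cO_\infty$ and $\delta:A\ot U\to B\ot U$ are isomorphisms with $\alpha\ot\id_U\sim\delta\ot\id_{\cO_\infty}$. Then $A\cong B$.
\end{cor}

\begin{proof}
Identify $\cW$ with $U\ot\cW$, and put $\beta=\delta\ot\id_\cW$. The relation in Definition \ref{Dinv} already holds in the subalgebra $B\ot U\ot\cO$ of $M(B\ot U\ot\cW)\ot\cO$.
\end{proof}

We now explain how the amenable classification is contained in these results.

\begin{cor}[Theorem 14.9 of \cite{GL}]\label{CGL}
Let $A$ and $B$ be finite separable simple amenable $\cZ$-stable \CA s which satisfy the UCT. If there is an isomorphism $\Gamma:\mathrm{Ell}(A)\to\mathrm{Ell}(B)$, then $A\cong B$.
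\end{cor}

\begin{proof}
By \cite{ERS}, there are non-unital hereditary subalgebras $A_0\subset A\ot\cK$ and $B_0\subset B\ot\cK$ whose scales are finite, continuous and matched by $\Gamma$. The algebras $A_0\ot\cO$ and $B_0\ot\cO$ are stable Kirchberg algebras. By \cite{Ph} and the UCT, an isomorphism $\alpha$ between them induces $\Gamma$ on $K$-theory. By \cite{EGLN1}, an isomorphism $\beta:A_0\ot\cW\to B_0\ot\cW$ induces $\Gamma$ on traces.

Put $M=M(B_0\ot\cW)$. Since the scale is continuous, $B_0\ot\cW$ is the only non-trivial ideal of $M$ \cite{Li}. Moreover $K_1(M)=0$, and the traces identify $K_0(M)$ with $\Aff(T(B_0))$ (see \cite{LN}). The latter group is divisible, so the UCT gives
\[
KK(A_0\ot\cO,M\ot\cO)=\mathrm{Hom}(K_0(A_0),\Aff(T(B_0))).
\]
On $K_0$, the maps $\rho_{A_0}$ and $\rho_{B_0}$ induce the pairings with traces. Since $\Gamma$ respects the pairings, the two maps in Definition \ref{Dinv} have the same $KK$-class. Both send non-zero elements to full elements. By Theorem \ref{TKir}, $(\alpha,\beta)$ is an isomorphism $\Inv(A_0)\cong\Inv(B_0)$.

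By Theorem \ref{Tstable} and \cite{Br}, there is an isomorphism $A\ot\cK\to B\ot\cK$. By \eqref{EO} and \eqref{EW}, it induces $\Gamma$ on $K_0$ and on traces. Since $\Gamma$ preserves the scales, either both algebras are unital and the classes of the units are matched, or both are non-unital and the ranks of their strictly positive elements are matched. We conclude as in the proof of Theorem \ref{Tmain}.
\end{proof}

\begin{rem}
One cannot drop $\cZ$-stability from Theorem \ref{Tmain}. Indeed, isomorphisms $\cO\cong\cZ\ot\cO$ and $\cW\cong\cZ\ot\cW$ give $\Inv(A)\cong\Inv(A\ot\cZ)$ for every separable $A$. Nor can one drop the pairing: all irrational rotation algebras have the same tensor product with $\cO_\infty$ and the same tensor product with $\cW$.

Two things are not claimed. First, for non-amenable $A$ we do not reduce $A\ot\cO_\infty$ and $A\ot\cW$ to groups and cones, and the example $\cW\ot C_r^*(\mathbb F_2)$ shows that $K$-theory and traces cannot do this. Second, for amenable $A$ without the UCT we do not know whether the relation in Definition \ref{Dinv} can be tested on $K_0$ alone. So Conjecture D of \cite{Sc2} and the UCT problem are not settled here.
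\end{rem}

\end{document}
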